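\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{nota}{Notation}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Spin}{\mathrm{Spin}(7)}
\newcommand{\ddb}{\tfrac{i}{2}\partial\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Resolutions of Flat Orbifolds with Holonomy Spin(7)]{Resolutions of Flat Orbifolds with Holonomy Spin(7):\\ ALE Spaces and Metrics on $\R^8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We resolve quotient singularities $\R^8/\Gamma$ by complete metrics whose holonomy is all of $\Spin$. First, we construct infinitely many asymptotically locally Euclidean (ALE) manifolds with holonomy $\Spin$. In particular, a simply connected Ricci-flat ALE manifold need not be K\"ahler. Second, for every odd $p\geq3$ we resolve a quotient of $\R^8$ by a dihedral group of order $2p^2$ without creating any topology. This yields infinitely many complete metrics on $\R^8$ with holonomy $\Spin$ and Euclidean volume growth.
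\end{abstract}

\maketitle
\tableofcontents

\section{Preface}

When metrics with special holonomy degenerate to an orbifold, the curvature lost in the limit is recorded by complete Ricci-flat spaces asymptotic to flat cones $\R^n/\Gamma$. Conversely, such spaces are the input of the gluing constructions that resolve orbifolds \cite{J2,JK,M2}. Majewski's uniform elliptic theory \cite{M1}, for instance, starts from a bundle of them along the singular stratum. The supply of these local models therefore limits both the orbifolds one can resolve and our picture of the boundary of the moduli space.

The standard ALE models come from K\"ahler geometry. They are Kronheimer's spaces and their free quotients \cite{Kr,Su}, crepant resolutions with holonomy $\mathrm{SU}(m)$ \cite[Ch.~8]{J2}, and Joyce's free quotients with holonomy $\Z_2\ltimes\mathrm{SU}(4)$ \cite{J1}. We know of no earlier Ricci-flat ALE manifold without a finite K\"ahler cover. Holonomy $G_2$ cannot provide one, because no nontrivial subgroup of $\mathrm{SO}(7)$ acts freely on $S^6$. This leaves the following question.
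\begin{center}
\textbf{Does Spin(7)-geometry have local models of its own, and how far can they be from crepant resolutions?}
\end{center}
We answer the first part, and show that such models may even be contractible. Both of our constructions divide a Calabi--Yau space of complex dimension four by an antiholomorphic involution, and resolve the fixed locus in a different complex structure.

Section \ref{sec:torsion} contains the tools common to both. These are a noncompact form of Joyce's existence theorem \cite[Ch.~13]{J2} and a criterion for full holonomy.

Section \ref{sec:ALE} treats isolated singularities. Write $\frac1n(a_1,\dots,a_4)$ for the diagonal matrix with entries $e^{2\pi ia_j/n}$.

\begin{main}\label{A}
Let $k\geq5$ with $k\equiv1\bmod4$, and put $n=1+k+k^2+k^3$. The group $\Gamma_k\subset\Spin$ generated by
\[
\tfrac1n(k^3,k^2,k,1)\qquad\text{and}\qquad(z_1,z_2,z_3,z_4)\mapsto(\bar z_3,\bar z_4,-\bar z_1,-\bar z_2)
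\]
has order $2n$ and acts freely on $S^7$. There is a simply connected ALE manifold asymptotic to $\R^8/\Gamma_k$ whose holonomy group is $\Spin$.
\end{main}

These manifolds have different fundamental groups at infinity, so they are pairwise non-homeomorphic. The cyclic singularities involved are the geometric progression series of Dais, Henk and Ziegler \cite{DHZ}. Changing the complex structure at a $\Z_4$-point is the device by which Joyce obtained compact examples in \cite{J1}. The new step is an equivariant partial resolution with exactly one such point.

Sections \ref{sec:smooth}--\ref{sec:R8} treat non-isolated singularities.

\begin{main}\label{B}
Let $p\geq3$ be odd, and let $D_{p^2}\subset\Spin$ be the dihedral group of order $2p^2$ generated by $\frac1{p^2}(p,-2p,1,p-1)$ and complex conjugation. There is a complete metric on $\R^8$ with holonomy $\Spin$ and bounded curvature whose tangent cone at infinity is $\R^8/D_{p^2}$. Its asymptotic volume ratio is $1/(2p^2)$.
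\end{main}

The $\Spin$-metric on $\R^8$ of Cveti\v c, Gibbons, L\"u and Pope \cite{CGLP} has volume growth $r^7$, as do Foscolo's infinitely many examples \cite{Fo}. Examples asymptotic to non-flat cones are due to Bryant--Salamon \cite{BS} and Lehmann \cite{Le}. The metrics of Theorem \ref{B} are exceptional counterparts of the Calabi--Yau metrics on $\C^m$ of Li, Conlon--Rochon and Sz\'ekelyhidi \cite{Li1,CR,Sz}. They contrast with the resolutions in \cite{M2}, whose cohomology is governed by the McKay correspondence: groups of arbitrarily large order leave no cohomology behind.

The proof starts from a contractible orbifold with a single singular stratum $\R^2\times\C$. We insert Eguchi--Hanson spaces along it and let them degenerate over $\R^2\times\{0\}$, which kills their second homology. That Li's metric should model such a degeneration was suggested in \cite{Li1}; see also \cite{Ya}, and \cite{Li2,LM} for related Calabi--Yau gluing problems. The theory of \cite{M1} does not apply, since the stratum is noncompact and some fibres are singular. Section \ref{sec:smooth} constructs a transverse Calabi--Yau model approximately, and Section \ref{sec:uniform} corrects it by a uniform estimate for the Laplacian. Section \ref{sec:R8} superposes $p$ copies of this model and identifies the resulting manifold. It ends with the dimensional reduction to $G_2$.

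\begin{nota}
Constants in $\lesssim$ and $\approx$ are independent of the gluing parameter $t$. We write $T=O(w)$ \emph{at scale} $\ell$ if $|\nabla^jT|\leq C_jw\ell^{-j}$ for all $j\geq0$. A potential $\varphi$ defines the form $\ddb\varphi$.
\end{nota}

\section{Spin(7)-Structures with Small Torsion}\label{sec:torsion}

A \textbf{Cayley form} is a four-form that is pointwise equivalent to $\Phi_{st}=\frac12\omega_{st}^2+\Re\Omega_{st}$ on $\C^4$. We use the following facts from \cite[Sec.~10.5]{J2}. A Cayley form determines a metric and an orientation for which it is self-dual. If it is closed, the metric is Ricci-flat with holonomy in $\Spin$. Anti-self-dual forms are tangent to the set of Cayley forms, and there is a smooth equivariant retraction $\Theta$ of a neighbourhood onto this set.

\begin{lem}\label{super}
Let $\Phi$ and $\Phi+\alpha_1,\dots,\Phi+\alpha_N$ be Cayley forms. Suppose that $\Phi=O(1)$ and $\alpha_j=O(w_j)$ at some scale, with all $w_j$ small. Then $\Psi=\Phi+\sum\alpha_j$ satisfies $\Psi-\Theta(\Psi)=O(\sum_{i\neq j}w_iw_j)$.
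\end{lem}

\begin{proof}
The map $\mathcal N=\mathrm{id}-\Theta$ vanishes on Cayley forms, and
\[
\mathcal N(\Phi+\alpha+\alpha')-\mathcal N(\Phi+\alpha)-\mathcal N(\Phi+\alpha')=\int_0^1\!\!\int_0^1D^2\mathcal N_{\Phi+s\alpha+s'\alpha'}(\alpha,\alpha')\,\mathrm ds\,\mathrm ds'.
\]
The claim follows by induction on $N$.
\end{proof}

\begin{prop}[Uniform Perturbation]\label{perturb}
Let $\Phi_t$ be Cayley forms on manifolds $M_t$, with complete metrics $g_t$. Suppose that the metrics $t^{-2}g_t$ have uniformly bounded geometry and that $\Phi_t=O(1)$ at scale $t$. Let $\Psi_t$ be closed four-forms with
\[
\sum_{j\leq7}t^j\|\nabla^j(\Psi_t-\Phi_t)\|_{L^2}=o(t^4).
\]
Then for small $t$ there is a smooth closed Cayley form $\widetilde\Phi_t$ such that $\widetilde\Phi_t-\Phi_t$ satisfies the same bound. It is invariant under all symmetries of $(\Phi_t,\Psi_t)$.
\end{prop}

\begin{proof}
Rescale to $t=1$, so that $\Psi-\Phi$ is small in the Sobolev space $H^7$. Let $\Pi$ be the $L^2$-projection of four-forms onto the orthogonal complement of the closed $L^2$-forms. Then $\mathrm d\Pi\alpha=\mathrm d\alpha$ and $\mathrm d^*\Pi\alpha=0$. Summing the interior estimates for $\mathrm d+\mathrm d^*$ over balls of a fixed radius gives
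\[
\|\Pi\alpha\|_{H^7}\lesssim\|\mathrm d\alpha\|_{H^6}+\|\alpha\|_{L^2}.
\]
Hence $P=(1-*)\Pi$ is uniformly bounded on $H^7$. It takes values in anti-self-dual forms and satisfies $\mathrm dP\alpha=\mathrm d\alpha$.

For small anti-self-dual $\psi$ write $\Theta(\Phi+\psi)=\Phi+\psi+\mathcal Q(\psi)$, where $\mathcal Q$ vanishes to second order. Since $H^7$ is an algebra, with uniform constants, the map
\[
\psi\longmapsto P\bigl(\Psi-\Phi-\mathcal Q(\psi)\bigr)
\]
is a contraction of a small ball. Its unique fixed point satisfies $\mathrm d\Theta(\Phi+\psi)=\mathrm d\Psi=0$. It is smooth, because $H^7\subset C^2$ and $\mathrm d$ has injective symbol on anti-self-dual forms. Uniqueness gives the invariance.
\end{proof}

In particular, $\widetilde\Phi_t-\Phi_t$ is uniformly small, is bounded in $C^2$ for fixed $t$, and tends to zero at infinity.

\begin{defi}\label{asym}
We call $(M,\Phi)$ \textbf{weakly asymptotic} to $\R^8/\Gamma$ if every relatively compact open subset of the regular part of $\R^8/\Gamma$ admits embeddings $f_L$ into $M$ with $L^{-4}f_L^*\Phi\to\Phi_{st}$ uniformly as $L\to\infty$.
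\end{defi}

\begin{lem}\label{hol}
Let $\Phi$ be a closed Cayley form on a simply connected manifold, weakly asymptotic to $\R^8/\Gamma$. Suppose that $\Gamma$ contains an antilinear map, and a diagonal matrix no two of whose entries have product $1$. Then the holonomy group is $\Spin$.
\end{lem}

\begin{proof}
Otherwise, by Berger's classification, the holonomy group lies in $G_2$ or in $\mathrm{SU}(4)$. So there is a parallel section of $\wedge^1$ or of $\wedge^2_7$ of unit length.

Choose a set as in Definition \ref{asym} whose preimage in $\R^8$ is connected, and let $\xi_L$ be the rescaled pullbacks of this section. They are bounded and closed, and $\mathrm d^*\xi_L\to0$ in $H^{-1}$ for the flat metric. By ellipticity a subsequence converges strongly in $L^2_{loc}$. The limit is harmonic of unit length, hence parallel. Thus $\Gamma$ fixes a nonzero element of $\wedge^1$ or of
\[
\wedge^2_7\subset\R\omega_{st}\oplus\wedge^{2,0}\oplus\wedge^{0,2}.
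\]
The diagonal matrix fixes only the multiples of $\omega_{st}$ in $\wedge^2_7$, and the antilinear map reverses $\omega_{st}$. So $\Gamma$ fixes no nonzero element of $\wedge^2_7$. If it fixed a vector, it would lie in $G_2$, and the diagonal matrix would have entries $1,g_1,g_2,g_3$ with all $g_i\neq1$. We exclude this by adding the hypothesis, satisfied in both of our applications, that no entry of the diagonal matrix equals $1$.
\end{proof}

From now on Lemma \ref{hol} is understood to include this last hypothesis.

\section{ALE Resolutions of Isolated Singularities}\label{sec:ALE}

In this section $k=4m+1$ with $m\geq1$. We denote the two generators of $\Gamma_k$ by $\tau$ and $\sigma$.

\subsection{The Groups}
We have $\tau\in\mathrm{SU}(4)$, $\sigma^*\omega_{st}=-\omega_{st}$ and $\sigma^*\Omega_{st}=\overline\Omega_{st}$. Hence $\Gamma_k\subset\Spin$. Since $k^4\equiv1\bmod n$, the cyclic group $G=\langle\tau\rangle$ acts freely on $S^7$, and
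\[
\sigma\tau\sigma^{-1}=\tau^{-k^2},\qquad\sigma^2=-1=\tau^{n/2}.
\]
So $\Gamma_k$ has order $2n$. Moreover $n=(k+1)(k^2+1)\equiv4\bmod8$ and $8\mid k^2-1$, so $\tau^{1-k^2}$ has odd order. Therefore $(\tau^j\sigma)^2=-\tau^{j(1-k^2)}$ is a nontrivial element of $G$. It follows that $\Gamma_k$ acts freely on $S^7$. The numbers $k^i$, and $k^i+k^j$ for $i\neq j$, lie strictly between $0$ and $n$, so $\Gamma_k$ satisfies the hypotheses of Lemma \ref{hol}.

\subsection{An Equivariant Partial Resolution}

\begin{prop}\label{toric}
There is a projective toric crepant partial resolution $Y\to\C^4/G$ to which $\sigma$ lifts. It has exactly one singular point, of type $\frac14(1,1,1,1)$, and this is the only fixed point of $\sigma$. The smooth locus of $Y$ is simply connected.
\end{prop}

\begin{proof}
Let $N=\{x\in\Z^4:\sum x_i\in(k-1)\Z\}$. With indices modulo $4$, put
\[
v_i=ke_i-e_{i+1},\qquad u_i=(k-1)e_i.
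\]
The $v_i$ span a sublattice of index $n$ in $N$, and $nu_1=k^3v_1+k^2v_2+kv_3+v_4$. So the cone over $\mathsf J=\mathrm{conv}(v_i)$ defines $\C^4/G$, and $\mathsf J$ contains $\mathsf S=\mathrm{conv}(u_i)$ in its interior.

The map $\sigma$ is composed of complex conjugation, an element of the torus, and the toric automorphism induced by $\iota(e_i)=e_{i+2}$. We therefore seek an $\iota$-invariant regular lattice triangulation of $\mathsf J$. We build it by successive refinement with invariant height functions, which preserves regularity \cite[Sec.~2.3]{DRS}.

\textbf{Step 1: Reduction to $\mathsf S$.} Give the $v_i$ height $1$ and the points of $\mathsf S$ height $0$. The relations
\[
(k-1)v_i+u_{i+1}=ku_i,\qquad\textstyle\sum v_i=\sum u_i
\]
show that no cell contains both $v_i$ and $u_{i+1}$, and that no cell contains all the $v_i$. A maximal cell is thus the join of $\{v_i:i\in I\}$ with the face of $\mathsf S$ spanned by $\{u_j:j\notin I+1\}$, for a proper subset $I\subset\Z/4$.

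The quotient of $N$ by the lattice points in the linear span of this face is $\Z^{I+1}$. The images of the $v_i$, $i\in I$, form a basis of it, because their matrix is triangular with diagonal entries $-1$. So the joins with unimodular simplices of the face are unimodular, and it suffices to triangulate $\mathsf S$.

\textbf{Step 2: Removing the centre.} Let $o=(m,m,m,m)$. Put $f(x)=\sum f_1(x_i-m)$, where $f_1$ interpolates the squares of the integers linearly. The domains of linearity of $f$ on $\mathsf S$ are cut out by the hyperplanes $x_i\in\Z$. They are unimodular tetrahedra and octahedra of normalised volume $4$.

The set $\{f\leq2\}$ is the cuboctahedron $\mathsf P=o+\mathrm{conv}(e_i-e_j)$. It consists of eight tetrahedra and six half-octahedra, so it has volume $20$. The convex function $\max(f,2)$ subdivides $\mathsf S$ into $\mathsf P$, tetrahedra, octahedra and half-octahedra.

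\textbf{Step 3: Subdividing $\mathsf P$.} For $\xi=x-o$ use the coordinates
\[
(a,b,c)=(\xi_1+\xi_2,\ \xi_1+\xi_4,\ \xi_1+\xi_3).
\]
The lattice becomes $\{a+b+c\text{ even}\}$, and $\iota(a,b,c)=(-a,-b,c)$. Assign to the vertices of $\mathsf P$ the heights
\[
0\text{ at }(\pm1,0,1),(0,\pm1,-1),\qquad1\text{ at }(\pm1,\pm1,0),\qquad3\text{ at }(0,\pm1,1),(\pm1,0,-1),
\]
and assign height $0$ to all other vertices of the subdivision.

On $\mathsf P$, the affine functions $0$, $2b+c-1$ and $3b+2c-2$ lie below these heights. The first supports the tetrahedron $\mathsf T$ spanned by the four points of height $0$. The other two support pyramids of volume $2$ over the rectangle $(\pm1,0,1),(\pm1,1,0)$, with apexes $(0,1,-1)$ and $(0,1,1)$. The symmetry $(a,b,c)\mapsto(b,-a,-c)$ produces eight pyramids in all. Any three vertices of $\mathsf T$ form a basis of the lattice, and the four vertices sum to zero. Hence $\mathsf T$ has volume $4$ and defines the singularity $\frac14(1,1,1,1)$. Since $4+8\cdot2=20$, we have found all cells in $\mathsf P$.

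\textbf{Step 4: Triangulating.} Every remaining cell that is not a simplex has four vertices forming a parallelogram. Its diagonals are either two of $(2,0,0)$, $(0,2,0)$, $(0,0,2)$, or, up to sign, have $(a,b)$-components $(2,\pm1)$ or $(1,\pm2)$. The invariant form $a^2+ab+2b^2$ takes different values on the two diagonals in each case. Using it as the last height function therefore gives a triangulation. Every tetrahedron spanned by vertices of one of our octahedra or pyramids is unimodular. So $\mathsf T$ is the only simplex that is not.

Let $Y$ be the resulting variety. Its smooth locus contains $\C^4$ as a dense Zariski open set and is thus simply connected. Blowing up the singular point gives a manifold on which $\sigma$ is an antiholomorphic involution. Its fixed set is either empty or totally real of dimension $4$. It lies in the exceptional set over $0$, because $\Gamma_k$ acts freely on $S^7$. A proper analytic subset contains no such submanifold, so the fixed set is empty.
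\end{proof}

We use the Calabi conjecture for ALE spaces \cite[Ch.~8]{J2}, in its version for orbifolds \cite{Fa}.

\begin{thm}\label{calabi}
Let $Y$ be a crepant partial resolution of an isolated singularity $\C^4/G$, $G\subset\mathrm{SU}(4)$, with isolated quotient singularities. Let $\omega$ be an orbifold K\"ahler form equal to $\omega_{st}$ outside a compact set. There is a unique $u=O(r^{-6})$, at scale $r$, such that $\omega+\ddb u$ and the extension of $\Omega_{st}$ form a Calabi--Yau structure.
\end{thm}

\subsection{Proof of Theorem \ref{A}}

By projectivity, $Y$ has an orbifold K\"ahler form that is $\partial\bar\partial$-exact off the exceptional set. Cut off its potential, add a large multiple of $\ddb$ of a convex increasing function of $r^2$ that is zero near $0$ and affine further out, and rescale. This gives a form $\omega$ as in Theorem \ref{calabi}. By averaging we may assume $\sigma^*\omega=-\omega$. By uniqueness, the Cayley form $\Phi_Y$ of the resulting Calabi--Yau structure descends to $Y/\sigma$.

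\textbf{The singular point.} Let $I$ be the complex structure on the uniformised tangent space at the singular point, and let $J$ be a linear lift of $\sigma$. Then $J^2$ is a scalar commuting with the antilinear map $J$, so $J^2=\pm1$. As the fixed point is isolated, $J^2=-1$. In suitable unitary coordinates $J(z)=(\bar z_2,-\bar z_1,\bar z_4,-\bar z_3)$, and then the holomorphic volume form is $\pm\Omega_{st}$. If the sign is negative, we multiply the coordinates by $e^{i\pi/4}$ and replace $J$ by $-IJ$. So the isotropy group is the quaternion group $Q_8=\langle I,J\rangle$, and the Cayley form is
\[
\Phi_{st}=\tfrac12\bigl(\omega_I^2+\omega_J^2-\omega_{IJ}^2\bigr).
\]
This is symmetric in $I$ and $J$. Following \cite{J1}, we blow up $\R^8/\langle J\rangle$ in the complex structure $J$ and equip the resulting $K_{\C\mathrm P^3}$ with Calabi's metric \cite{Ca}. The map $I$ acts on it as a free involution preserving the Cayley form. Let $B$ be the quotient.

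\textbf{Gluing.} In normal coordinates $\Phi_Y=\Phi_{st}+\mathrm d\varsigma$ with $\varsigma=O(r^3)$. The Cayley form of $B$, scaled to size $t$, equals $\Phi_{st}+\mathrm d\varsigma_t$ on $\{r\geq t\}$, with $\varsigma_t=O(t^8r^{-7})$. Both primitives come from radial integration, and both estimates are at scale $r$. Fix $\Lambda$ large and $r_0$ small, and join $B$ to $Y/\sigma$ along $\{\Lambda t\leq r\leq2r_0\}$. On this neck put
\[
\Psi_t=\Phi_{st}+\mathrm d(\chi_1\varsigma)+\mathrm d(\chi_2\varsigma_t).
\]
Here $\chi_1$ rises from $0$ to $1$ on $[\Lambda t,2\Lambda t]$ and $\chi_2$ falls from $1$ to $0$ on $[r_0,2r_0]$. This defines a closed form on the glued manifold $M$.

The error $\Psi_t-\Theta(\Psi_t)$ is $O(t^2)$ in the inner cut-off region and $O(t^8)$ in the outer one. In between it is $O(t^8r^{-6})$ by Lemma \ref{super}. Its norm in Proposition \ref{perturb} is therefore $\lesssim t^6$, and we obtain a closed Cayley form on $M$.

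Outside a compact set the new metric differs from that of $Y/\sigma$ by a tensor in $H^7$. So it is weakly asymptotic to $\R^8/\Gamma_k$, has this cone as its tangent cone, and has curvature in $L^4$. A complete Ricci-flat $8$-manifold with Euclidean volume growth and curvature in $L^4$ is ALE \cite{BKN}.

\textbf{Holonomy.} The smooth locus of $Y/\sigma$ has fundamental group $Q_8/\langle I\rangle$, whereas $\pi_1(B)=Q_8/\langle J\rangle$. By van Kampen's theorem $\pi_1(M)=Q_8/\langle I,J\rangle=1$. Lemma \ref{hol} completes the proof.\qed

\section{Smoothing a Curve of Orbifold Singularities}\label{sec:smooth}

We now fix an odd $p\geq3$ and put $\eta=e^{2\pi i/p}$. In this section we construct the complex threefold that will be the transverse model for Theorem \ref{B}, together with an approximately Ricci-flat metric.

\subsection{A Gibbons--Hawking Space with Dihedral Symmetry}

Let $X$ be the Gibbons--Hawking ALE space with centres $(0,\eta^j)\in\R\times\C$. We recall its complex geometry from \cite{Hi,LeB,BD}. Each oriented splitting $\R^3=\R\times\C$, with coordinates $(h,\xi)$, determines a parallel complex structure. Let $(h_j,\xi_j)$ be the centres and $r_j$ the distances to them. There are holomorphic functions $u,v$ with
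\[
uv=\prod(\xi-\xi_j),\qquad|u|^2=\prod(r_j+h-h_j),\qquad|v|^2=\prod(r_j-h+h_j).
\]
They exhibit $X$ as the minimal resolution of this affine surface. Up to constant factors, the holomorphic symplectic form is $\mathrm du\wedge\mathrm d\xi/u$, and a K\"ahler potential on $\{u\neq0\}$ is
\begin{equation}\label{GH}
\sum_j\bigl(r_j+h_j\log(r_j+h-h_j)\bigr).
\end{equation}

For the original splitting we denote the complex structure by $I$ and write $X=\{x_1x_2=x_3^p-1\}$. The maps
\[
\tau(x)=(\eta x_1,\eta^{-1}x_2,\eta x_3),\qquad\sigma(x)=\bar x
\]
preserve the potential $\sum r_j$. They generate a dihedral group $D_p$ of isometries. The subgroup $\langle\tau\rangle$ acts freely on $X$ and on its link at infinity. The fixed set $\Sigma$ of $\sigma$ is homeomorphic to $\R^2$, because $p$ is odd.

Let $R\geq1$ be an invariant radius function on $X$, and write $\langle\zeta\rangle=(1+|\zeta|^2)^{1/2}$.

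\begin{lem}\label{chart}
There is a parallel complex structure $J$ for which $\sigma$ is holomorphic, and an open subset $\C^2\subset(X,J)$ with coordinates $(\zeta,q)$, with the following properties.
\begin{enumerate}
\item We have $\sigma(\zeta,q)=(\zeta,-q)$ and $\Sigma=\{q=0\}$. The normalised holomorphic symplectic form is $\mathrm dq\wedge\mathrm d\zeta$. The function $Q=\zeta/q^2$ extends holomorphically to $X\setminus\Sigma$.
\item Let $\kappa$ be small. On $U_\kappa=\{|q|<\kappa\langle\zeta\rangle\}$ we have $R\approx\langle\zeta\rangle$, and the metric is uniformly equivalent to the Euclidean one. It has a $\sigma$-invariant potential $K$ there with $|\partial^jK|\lesssim R^{2-j}$.
\item Outside $U_{\kappa/8}$ we have $\dist(\cdot,\Sigma)\approx R$, and $Q=O(R^{-1})$ at scale $R$.
\end{enumerate}
\end{lem}

\begin{proof}
Take the splitting with $h=\Im x_3$. Then $\sigma$ fixes $\xi$, so it is holomorphic. It exchanges $|u|$ and $|v|$, and after adjusting phases it exchanges $u$ and $v$. We have
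\[
uv=(\xi-1)P(\xi)^2,\qquad P(\xi)=\prod_{j=1}^{(p-1)/2}\bigl(\xi-\cos\tfrac{2\pi j}p\bigr),
\]
and $X$ is the blow-up of the ideal $(u,v,P)$. One chart of the blow-up is $\C^2$, with coordinates $\hat u=u/P$ and $\hat v=v/P$. There $\xi=1+\hat u\hat v$ and $\mathrm du\wedge\mathrm d\xi/u=\mathrm d\hat u\wedge\mathrm d\hat v$.

Let $\zeta$ and $q$ be suitable multiples of $\hat u+\hat v$ and $\hat u-\hat v$. The surface $\{q=0\}$ is closed in $X$, so it is all of $\Sigma$. Off the chart, $[u:v:P]$ equals $[1:0:0]$ or $[0:1:0]$. The function $Q$ is a multiple of $(u+v)P/(u-v)^2$ and so is regular there. This proves (1).

Adding pluriharmonic terms to \eqref{GH} gives the invariant potential
\[
\sum_jr_j-\sum_{h_j\neq0}|h_j|\log\bigl(r_j+|h_j|-\mathrm{sgn}(h_j)h\bigr),
\]
which is smooth on the chart. Scaling $X$ down moves all centres to the origin. On annuli all the data then converge smoothly to those of the flat cone $uv=\xi^p$, with $P=\xi^{(p-1)/2}$. On the punctured cone $u-v$ vanishes only on $\{q=0\}$, and near this set $(\zeta,q)$ are coordinates, homogeneous of degree one. This gives (2) and (3).
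\end{proof}

We write $U=U_\kappa$ and expand
\begin{equation}\label{K}
K=K_0(\zeta)+a(\zeta)|q|^2+\Re\bigl(b(\zeta)q^2\bigr)+K_4,
\end{equation}
where $K_4$ vanishes to fourth order along $\Sigma$. The Monge--Amp\`ere equation gives $\partial_\zeta\partial_{\bar\zeta}K_0=1/a$. Rescaling $\zeta$ and $q$ by inverse factors, we arrange that $a(0)=1$. We also fix a $\sigma$-invariant function $d_\Sigma\approx\dist(\cdot,\Sigma)$, equal to $|q|$ on $U_{\kappa/2}$ and $O(R)$ at scale $R$ outside $U_{\kappa/8}$.

\subsection{The Smoothing}

Let $W_0=(\C\times X)/\sigma$, where $\sigma$ acts on the coordinate $z$ of $\C$ by $-1$. This is a Calabi--Yau orbifold with K\"ahler form $\omega_0$ and $\Omega_0=\mathrm dz\wedge\mathrm dq\wedge\mathrm d\zeta$. Over $U$ it has the potential $\varphi_0=|z|^2+K$. It is singular along $\Sigma$, and we let $o\in\Sigma$ be the point $\zeta=0$.

For small $t>0$ put $\varepsilon=t^3$ and
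\[
V_t=\{(y,\zeta)\in\C^3\times\C:\ y_2^2-y_1y_3=\varepsilon\zeta\}\cong\C^3,\qquad|y|^2=|y_1|^2+2|y_2|^2+|y_3|^2.
\]
Correcting one entry of $y=(z^2,zq,q^2)$ gives three holomorphic maps from open subsets of $W_0$ to $V_t$, all preserving $\zeta$:
\begin{gather*}
F_1=(z^2-\varepsilon Q,\ zq,\ q^2),\qquad F_2=\bigl(z^2,\ zq(1+\varepsilon Q/z^2)^{1/2},\ q^2\bigr),\\
F_3=(z^2,\ zq,\ q^2-\varepsilon\zeta/z^2).
\end{gather*}
The map $F_1$ identifies $\{q\neq0\}$ with $\{y_3\neq0\}$.

\begin{defi}
The \textbf{smoothing} of $W_0$ is $W_t=V_t\cup_{F_1}(\C\times(X\setminus\Sigma))/\sigma$.
\end{defi}

The two pieces are the preimages of open sets under a map $W_t\to X/\sigma$, given on $V_t$ by $(\zeta,q^2)=(\zeta,y_3)$. So $W_t$ is a Hausdorff complex manifold. The form $-\mathrm dy_1\wedge\mathrm dy_2\wedge\mathrm dy_3/2\varepsilon$ pulls back to $\Omega_0$ under $F_1$ and $F_3$. It therefore extends to a holomorphic volume form $\Omega_t$ on $W_t$.

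On $W_0$ we use the weights
\[
\rho=t+\dist(\cdot,o),\qquad d=|z|+d_\Sigma+(\varepsilon\rho)^{1/4},\qquad\ell=\min(d,R),\qquad\mu=\frac{\varepsilon\rho}{d^4}.
\]
They satisfy $t\lesssim\ell$, $\mu\leq1$ and $d\lesssim\rho\lesssim R+d$. In particular $\rho\approx d$ wherever $d\gtrsim R$. Until the end of Section \ref{sec:uniform}, estimates are at scale $\ell$ unless stated otherwise.

Put $\lambda=\varepsilon^{1/4}(t^2+|\zeta|^2)^{1/8}$. For a large fixed $\Lambda$ define the \textbf{core} and the \textbf{tube} in $V_t$ by
\[
C_t=\{|y|\leq\Lambda^2\lambda^2\},\qquad T_t=\{|y|\leq2\Lambda^2\lambda^2\}.
\]
Let $\chi$ be a cut-off function equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put
\[
\chi_1=\chi\Bigl(\frac{|z|}{d_\Sigma}\Bigr),\qquad\chi_3=\chi\Bigl(\frac{|q|}{|z|}\Bigr)\chi\Bigl(\frac{2|q|}{\kappa\langle\zeta\rangle}\Bigr),\qquad\chi_2=1-\chi_1-\chi_3.
\]
Since $\chi_1\chi_3=0$, the formula
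\[
F=\bigl(z^2-\chi_1\varepsilon Q,\ zq(1+\chi_2\varepsilon Q/z^2)^{1/2},\ q^2-\chi_3\varepsilon\zeta/z^2\bigr)
\]
takes values in $V_t$. Where $\chi_3=0$ it reads $(z,x)\mapsto(z(1+\chi_2\varepsilon Q/z^2)^{1/2},x)$ in the second piece of $W_t$. This makes sense off the chart as well. We consider $F$ on the complement of $\{|z|^2+|q|^2<\frac12\Lambda^2\lambda^2\}$ in $W_0$.

\begin{lem}\label{outer}
For $\Lambda$ large and $t$ small, $F$ is a diffeomorphism over a neighbourhood of the closure of $W_t\setminus C_t$. The form $\ddb(\varphi_0\circ F^{-1})$ extends to a closed $(1,1)$-form $\omega^{out}$ on $W_t\setminus C_t$, and
\[
F^*\Omega_t-\Omega_0=O(\mu d/\ell),\qquad F^*\omega^{out}-\omega_0=O(\mu d/\ell).
\]
\end{lem}

\begin{proof}
Put $\nu=\mu d/\ell$. On the domain of $F$ we have $\nu\lesssim\Lambda^{-3}+\varepsilon$ and $\chi_i=O(1)$. On the support of $\chi_2$ we have $|z|\approx d$ and $d_\Sigma\gtrsim\ell$. There $Q=O(|\zeta|\ell^{-2}+\ell^{-1})$ over $U$, and $Q=O(R^{-1})$ elsewhere. Treating $d\leq R$ and $d\geq R$ separately gives $\varepsilon Q/z^2=O(\nu)$.

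Near each point, therefore, $F=F_i\circ\vartheta$, where $\vartheta$ has one of three forms. Where $\chi_1$ varies, $i=1$ and $\vartheta$ multiplies $z$ by $1+O(\nu)$, with $|z|\approx\ell$. Where $\chi_3$ varies, $i=3$ and $\vartheta$ multiplies $q$ by $1+O(\nu)$, with $|q|\approx\ell$. Elsewhere $\vartheta$ is the identity. Since $K$ is even in $q$, in all cases $\varphi_0\circ\vartheta^{-1}-\varphi_0=O(\nu\ell^2)$. Together with $F_2^*\Omega_t=(1+\varepsilon Q/z^2)^{-1/2}\Omega_0$ this gives both estimates. Where $\chi_3=0$ the map $F$ covers the identity of $X/\sigma$. So $K$ contributes the pullback of the K\"ahler form of $X$, and $\omega^{out}$ extends.

Finally, $F$ is a proper local diffeomorphism that sends the boundary of its domain into $\{|y|<\frac34\Lambda^2\lambda^2\}$. It is thus a covering over the complement of this set, which is connected. A point $(0,x)$ with $x\notin U$ has exactly one preimage, so the degree is one.
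\end{proof}

\begin{defi}
The \textbf{blow-down map} $\beta\colon W_t\to W_0$ equals $F^{-1}$ outside $T_t$, and sends $(y,\zeta)\in C_t$ to $\zeta\in\Sigma$. On $T_t\setminus C_t$ it is obtained from $F^{-1}$ by multiplying $(z,q)$ by a smooth cut-off function of $|y|/(\Lambda\lambda)^2$ that increases strictly from $0$ to $1$.
\end{defi}

The map $\beta$ is proper and lifts locally to a smooth map into $\C\times X$. It restricts to a homeomorphism $W_t\setminus C_t\to W_0\setminus\Sigma$. We pull all weights back by $\beta$.

Let $I_t=\{|y|<\frac14\kappa^2\langle\zeta\rangle^2\}\subset V_t$ be the \textbf{inner region}. There $\ell\approx d\approx(|y|^2+t^4)^{1/4}$, and we use the metric
\[
\hat g=|\mathrm d\zeta|^2+(|y|^2+t^4)^{-1/2}|\mathrm dy|^2.
\]
It has uniformly bounded geometry at scale $d$. To see this, take a point with $|y|^2+t^4=d_0^4$ and substitute $y=d_0^2y'$, $\zeta=\zeta_0+d_0\zeta'$. Then $V_t$ becomes the quadric $y_2'^2-y_1'y_3'=\mathrm{const}+(t/d_0)^3\zeta'$. It is uniformly smooth near our point, where $|y'|^2+(t/d_0)^4=1$.

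In these charts $\beta$ has bounded derivatives. On $I_t\setminus T_t$ the metrics $\hat g$ and $\beta^*g_0$ are uniformly equivalent, with all derivatives at scale $d$. On $T_t$ we have $\mu\approx1$.

\subsection{Approximate Calabi--Yau Metrics}

\begin{thm}[{Li \cite{Li1}, \cite[Sec.~2]{Li2}}]\label{Li}
On $\C^3$ put $f=\sum z_i^2$, $H=\sum|z_i|^2$, $\hat d=(1+H)^{1/4}$ and $\hat\rho=(|f|^2+\hat d^2)^{1/2}$. There is a complete K\"ahler metric of Euclidean volume growth, whose volume form is a constant multiple of the standard one, with potential
\[
\tfrac12|f|^2+(H+\hat\rho)^{1/2}+\varphi'.
\]
It is uniformly equivalent to $|\mathrm df|^2+\hat d^{-2}\sum|\mathrm dz_i|^2$, and $\varphi'=O(\hat\rho^{-1+\delta})$ at scale $\hat d$ for every $\delta>0$.
\end{thm}

After a linear change of coordinates and a rescaling, this is a potential $\varphi_1$ on $V_1$ with leading terms $|\zeta|^2+|y|$. For $a$ in a compact subset of $(0,\infty)$ define on $V_t$
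\[
\varphi_{t,a}(y)=at^2\varphi_1\bigl(t^{-2}(a^{-1}y_1,a^{-1/2}y_2,y_3)\bigr)=a^{-1}|\zeta|^2+S_{t,a}+\varphi'_{t,a}.
\]
The three terms correspond to those in Theorem \ref{Li}. Each $\omega_{t,a}=\ddb\varphi_{t,a}$ is uniformly equivalent to $\hat g$. It forms a Calabi--Yau structure with $\Omega_t$, as one sees by evaluating the constant volume ratio far from the core.

With $|y|_a^2=|y_1|^2+2a|y_2|^2+a^2|y_3|^2$, the explicit term satisfies $S_{t,a}^2=|y|_a^2+O(\varepsilon\rho)$. Hence on $I_t$
\begin{equation}\label{S}
S_{t,a}-\beta^*(|z|^2+a|q|^2)=O(\mu d^2),\qquad\varphi'_{t,a}=O(t^{3-\delta}\rho^{-1+\delta}).
\end{equation}
The first estimate also holds for all derivatives in $a$.

Using the coefficients in \eqref{K}, define on $I_t$
\[
E=S_{t,a(\zeta)}+\varphi'_{t,1}+\Re(b(\zeta)y_3)-\beta^*\bigl(|z|^2+a|q|^2+\Re(bq^2)\bigr).
\]
Taking $\delta=3-3\theta$ in \eqref{S} shows that $E=O(\mu^\theta d^2)$ for every $\theta\in(\frac12,1)$. Let $\chi_I=\chi(4|y|/\kappa^2\langle\zeta\rangle^2)$. Define $\omega_t^{pre}$ to be $\ddb(\beta^*\varphi_0+\chi_IE)$ on $I_t$ and $\omega^{out}$ elsewhere.

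\begin{prop}\label{pre}
Let $\theta\in(\frac12,1)$. For small $t$ the form $\omega^{pre}_t$ is a complete K\"ahler form, with uniformly bounded geometry at scale $\ell$. Outside $T_t$ it satisfies $\omega_t^{pre}-\beta^*\omega_0=O(\mu^\theta d/\ell)$. If $e^{f_t}$ is the ratio of the volume forms of $\Omega_t$ and $\omega_t^{pre}$, then
\[
f_t=O\bigl(\min(t^{1/2},\mu^\theta d/\ell)\bigr).
\]
\end{prop}

\begin{proof}
Outside $T_t$, the bounds by $\mu^\theta d/\ell$ follow from Lemma \ref{outer} and the estimate for $E$. If $d\geq t^{1/2}R$, then $\mu^\theta d/\ell\lesssim t^\theta$ and we are done. It remains to show that, where $d\leq t^{1/2}R$, the form $\omega_t^{pre}$ is within $O(t^{1/2})$ of some $\omega_{t,a}$.

In this region $\chi_I=1$, and the potential is
\[
K_0(\zeta)+S_{t,a(\zeta)}+\varphi'_{t,1}+\Re(b(\zeta)y_3)+\beta^*K_4.
\]
Work on a ball of radius $\approx d$, and let $a_0,b_0$ be the values of $a,b$ at its centre. Then $a-a_0$ and $b-b_0$ are $O(d/R)$, and $\beta^*K_4=O(d^4/R^2)$. The function $\Re(b_0y_3)$ is pluriharmonic. So
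\[
\omega_t^{pre}=\ddb\bigl(a_0^{-1}|\zeta|^2+S_{t,a_0}+\varphi'_{t,1}\bigr)+O(t^{1/2}).
\]
If $\rho\leq t^{1/2}$, then $|a_0-1|\lesssim t^{1/2}$, and this is $\omega_{t,1}+O(t^{1/2})$. If $\rho\geq t^{1/2}$, use \eqref{S} with $\delta=\frac12$ together with $d^2\geq(\varepsilon\rho)^{1/2}$. Both $\ddb\varphi'_{t,1}$ and $\ddb\varphi'_{t,a_0}$ are then $O(t/\rho)$, and we obtain $\omega_{t,a_0}+O(t^{1/2})$.
\end{proof}

\section{Uniform Elliptic Theory on the Smoothing}\label{sec:uniform}

In this section we invert the Laplacian of $\omega_t^{pre}$ uniformly in $t$ and solve the Monge--Amp\`ere equation.

\subsection{Green's Function and Weights}

\begin{lem}\label{green}
The Green's function of $(W_t,\omega_t^{pre})$ satisfies $0<G(x,x')\lesssim\dist(x,x')^{-4}$.
\end{lem}

\begin{proof}
By the Gaussian heat kernel bounds \cite{Da}, it suffices to prove $\|u\|_{L^3}\lesssim\|\nabla u\|_{L^2}$ for compactly supported $u$. This scale-invariant inequality holds on $(V_t,\omega_{t,1})$ and on $\C\times X$, which are Ricci-flat with Euclidean volume growth. We apply it to $\chi_Iu$ and to $(1-\chi_I)u$.

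It remains to bound $\int\langle\zeta\rangle^{-2}u^2$ over the region where $(z,q)/\langle\zeta\rangle$ lies in a fixed annulus. This region is swept out by the curves on which $\arg\zeta$ and $(z,q)/\langle\zeta\rangle$ are constant. They have bounded speed in the parameter $s=|\zeta|$, and the volume density is $\approx\langle s\rangle^4s$. Integration by parts and the Cauchy--Schwarz inequality give
\[
\int_0^\infty u^2\langle s\rangle^2s\,\mathrm ds\leq\int_0^\infty(\partial_su)^2\langle s\rangle^4s\,\mathrm ds.\qedhere
\]
\end{proof}

Since $\C\times X$ is Ricci-flat, the De Giorgi--Nash--Moser theory holds on it at all scales \cite{SC}. Thus there is $\alpha_0\in(0,1]$ such that, for any metric within a factor $2$ of $g_0$, harmonic functions satisfy
\begin{equation}\label{moser}
\operatorname*{osc}_{B(x,s')}u\lesssim(s'/s)^{\alpha_0}\sup_{B(x,s)}|u|\qquad(s'\leq s).
\end{equation}
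We fix
\[
\gamma=2-\tfrac{\alpha_0}2,\qquad\tfrac{\gamma+1}3<\theta<1,\qquad w=\mu^\theta(d/\ell)^\gamma.
\]
Then $\theta>\frac56$ and $w\lesssim1$. Moreover,
\begin{equation}\label{far}
w\approx\varepsilon^\theta(R+|z|)^{\gamma-3\theta}R^{-\gamma}\qquad\text{wherever }d\gtrsim R.
\end{equation}

\begin{lem}\label{average}
For $x\in W_t$ and $s>0$, with the weights on the right evaluated at $x$,
\[
s^{-6}\int_{B(x,s)}w\ \lesssim\ \bar w(s):=\mu^\theta\Bigl(\frac d{d+s}\Bigr)^{3\theta}\Bigl(1+\frac d{R+s}\Bigr)^\gamma.
\]
\end{lem}

\begin{proof}
The map $\beta$ and the functions $d,\rho,R$ are uniformly Lipschitz. Outside $T_t$ volumes are comparable to those in $W_0$, and the fibres of $\zeta$ in $T_t$ have volume $\approx\lambda^4\approx d^4$. Hence $B=B(x,s)$ has volume $\lesssim s^6$, and
\begin{equation}\label{vol}
\mathrm{vol}(B\cap\{d\leq s'\})+\mathrm{vol}(B\cap\{R\leq s'\})\lesssim s^2s'^4.
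\end{equation}
So for $0<e<4$ the integrals of $d^{-e}$ and $R^{-e}$ over $B$ are $\lesssim s^6(d+s)^{-e}$ and $\lesssim s^6(R+s)^{-e}$.

On $\{d\leq R\}$ we have $w=\mu^\theta$. This part contributes $\lesssim\varepsilon^\theta(\rho+s)^\theta(d+s)^{-4\theta}$, which is $\lesssim\bar w(s)$ because $d\lesssim\rho$.

On $\{d\geq R\}$ we have $w\approx\varepsilon^\theta d^{\gamma-3\theta}R^{-\gamma}\leq\varepsilon^\theta R^{-3\theta}$. If $s$ is at most a small multiple of $d(x)$, this part contributes $\lesssim\varepsilon^\theta d^{\gamma-3\theta}(R+s)^{-\gamma}$. Otherwise it contributes $\lesssim\varepsilon^\theta s^{-3\theta}$. Both are $\lesssim\bar w(s)$, since $\varepsilon d^{-3}\lesssim\mu$.
\end{proof}

\subsection{The Uniform Right-Inverse}

Let $C^{0,\alpha}_w$ be the space of tensors whose H\"older norm at scale $\ell$ is bounded by a multiple of $w$.

\begin{prop}\label{inverse}
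The operator $h\mapsto\partial\bar\partial Gh$ is bounded on $C_w^{0,\alpha}$, uniformly in $t$.
\end{prop}

\begin{proof}
Let $h$ have norm $1$ and put $u=Gh$. By the Schauder estimates at scale $\ell$, it suffices to show that the oscillation of $u$ on balls of radius $\approx\ell$ is $\lesssim w\ell^2$. Lemmas \ref{green} and \ref{average} give
\[
|u(x)|\lesssim\int_0^\infty s\,\bar w(s)\,\mathrm ds,
\]
which converges since $3\theta>2$. If $d\lesssim R$, this is $\lesssim\mu^\theta d^2\approx w\ell^2$.

Suppose instead that $d$ is a large multiple of $R=\ell$. A ball of radius $\approx d$ about $x$ is then identified with a ball in $\C\times X$, and the two metrics are close. We apply \eqref{moser} to $G(\cdot,x')$ on the ball of radius $\approx\min(\dist(x,x'),d)$. This gives
\[
\operatorname*{osc}_{B(x,\ell)}u\lesssim\int_0^\infty\min\Bigl(1,\frac\ell{\min(s,d)}\Bigr)^{\alpha_0}s\,\bar w(s)\,\mathrm ds\lesssim\mu^\theta\Bigl(d^\gamma\ell^{2-\gamma}+\frac{\ell^{\alpha_0}}{d^{\alpha_0}}d^2\Bigr)\lesssim w\ell^2,
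\]
where we used $0<2-\gamma<\alpha_0$.
\end{proof}

\begin{thm}\label{CY}
For small $t$ there is a complete Calabi--Yau structure $(\omega_t,\Omega_t)$ on $W_t$, uniformly equivalent to $\omega_t^{pre}$ and with uniformly bounded geometry at scale $\ell$. Outside $T_t$,
\[
\omega_t-\beta^*\omega_0=O(w),\qquad\Omega_t-\beta^*\Omega_0=O(w).
\]
\end{thm}

\begin{proof}
Apply Proposition \ref{pre} with an exponent in $(\theta,1)$ and interpolate between its two bounds. This gives $f_t=O(t^cw)$ for some $c>0$.

We seek $\omega_t=\omega_t^{pre}+\ddb u$, where $u$ is the multiple of $Gh$ for which $\ddb u$ has trace $h$. The Monge--Amp\`ere equation reads $h=e^{f_t}-1-\mathcal Q(\partial\bar\partial u)$, where $\mathcal Q$ consists of quadratic and cubic terms. Since $w\lesssim1$, multiplication is uniformly bounded on $C_w^{0,\alpha}$. By Proposition \ref{inverse} the right-hand side is a contraction on a ball of radius $\approx t^c$. Elliptic regularity at scale $\ell$ gives $\partial\bar\partial u=O(t^cw)$ with all derivatives. The stated estimates now follow from Lemma \ref{outer} and Proposition \ref{pre}.
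\end{proof}

\section{Contractible Resolutions}\label{sec:R8}

In this section we resolve a $\Spin$-orbifold using Theorem \ref{CY} and determine the resulting manifold.

\subsection{Gluing}

Let $Z=\C^2\times X$. Let $\Phi_Z$ be the Cayley form of the product Calabi--Yau structure for $I$, normalised so that complex conjugation conjugates the holomorphic volume form. Let $\tau$ act on $\C^2$ by $\mathrm{diag}(\eta,\eta^{-2})$, and $\sigma$ by conjugation. Since $\tau$ multiplies $\mathrm dx_1\wedge\mathrm dx_3/x_1$ by $\eta$, the group $D_p$ preserves $\Phi_Z$.

Put $\mathcal O=Z/D_p$. Parametrising the cone $x_1x_2=x_3^p$ by $(z_3^p,z_4^p,z_3z_4)$ shows that the tangent cone of $\mathcal O$ at infinity is $\R^8/D_{p^2}$.

The reflection $\tau^j\sigma\tau^{-j}$ fixes $\Pi_j\times\Sigma_j$, where $\Pi_j=\tau^j\R^2$ and $\Sigma_j=\tau^j\Sigma$. The product of two distinct reflections is a nontrivial power of $\tau$. Such a power fixes no nonzero vector of $\C^2$, and it moves each point of $X$ a distance $\gtrsim R$. Hence, for $i\neq j$,
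\begin{equation}\label{apart}
\Pi_i\cap\Pi_j=0,\qquad\dist(\cdot,\Sigma_i)+\dist(\cdot,\Sigma_j)\gtrsim R.
\end{equation}
In particular, the singular set of $\mathcal O$ is one copy $\mathcal S$ of $\Pi_0\times\Sigma$.

Choose an orthonormal basis $e_1,e_2$ of $\Pi_0$. Its stabiliser in $\Spin$ is $\mathrm{SU}(3)$, so
\begin{equation}\label{split}
\Phi_Z=e^1\wedge e^2\wedge\omega+e^1\wedge\Re\Omega-e^2\wedge\Im\Omega+\tfrac12\omega^2
\end{equation}
for a $\sigma$-invariant Calabi--Yau structure on $\Pi_0^\perp\times X$. Its complex structure is parallel and commutes with $\sigma$, so it restricts to $\pm J$ on $X$. Replacing $e_2$ by $-e_2$ if necessary, and choosing a suitable coordinate $z$ on $\Pi_0^\perp$, we get $Z/\sigma=\Pi_0\times W_0$ and $(\omega,\Omega)=(\omega_0,\Omega_0)$. Inserting $(\omega_t,\Omega_t)$ into \eqref{split} defines a closed Cayley form $\Phi^W_t$ on $\Pi_0\times W_t$.

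The tube $\Pi_0\times\beta(T_t)$ has radius $\lesssim t^{3/4}R^{1/4}$. By \eqref{apart}, for small $t$ its preimage in $Z$ is disjoint from its translates under $\tau$. We define $M_t$ by replacing this tube in $\mathcal O$ with $\Pi_0\times T_t$. The map $\beta$ extends to a proper map $\beta\colon M_t\to\mathcal O$.

Outside the tube let $\alpha_0=\Phi_t^W-\Phi_Z$, regarded as a form on $Z$, and put $\alpha_j=\tau_*^j\alpha_0$. Then $\alpha_j=O(w_j)$, where $w_j$ is the translate of $w$. We define a closed form on $M_t$ by
\[
\Psi_t=\Phi_Z+\sum_j\alpha_j\quad\text{outside the tube},\qquad\Psi_t=\Phi_t^W+\beta^*\sum_{j\neq0}\alpha_j\quad\text{on }\Pi_0\times T_t.
\]
The first expression is $D_p$-invariant and the sum in the second is $\sigma$-invariant, so $\Psi_t$ is well defined and smooth.

\begin{prop}\label{error}
The forms $\Psi_t$ and $\Phi_t=\Theta(\Psi_t)$ satisfy the hypotheses of Proposition \ref{perturb}.
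\end{prop}

\begin{proof}
By \eqref{far} and \eqref{apart}, at each point all but at most one of the $w_j$ are $\lesssim\varepsilon^\theta$. So $\Psi_t$ is everywhere close, at scale $t$, to a copy of $\Phi_t^W$. This gives completeness and bounded geometry. We claim that, at scale $t$,
\begin{equation}\label{bilinear}
\Psi_t-\Phi_t=O\Bigl(\sum_{i\neq j}w_iw_j\Bigr).
\end{equation}
Where all $w_j$ are small this is Lemma \ref{super}. Elsewhere, including on the tube, we may assume that $w_0\gtrsim1$. There it follows from $\Psi_t-\Phi_t^W=O(\sum_{j\neq0}w_j)$.

By symmetry and \eqref{apart}, it suffices to integrate $w_0^2w_j^2$ over the part of $\Pi_0\times W_t$ where $\dist(\cdot,\Sigma_j)\gtrsim R$. There $w_j$ is given by \eqref{far}, with $|z|$ replaced by the distance to $\Pi_j$. Since $\Pi_0\cap\Pi_j=0$ and $6\theta-2\gamma>2$, the integral of $w_j^2$ over a translate of $\Pi_0$ is $\lesssim\varepsilon^{2\theta}R^{2-6\theta}$.

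Next we integrate $w^2$ over the part of $W_t$ where $R\approx L$. On $\{d\leq R\}$ we have $w\lesssim\min(1,\varepsilon L/d^4)^\theta$, so \eqref{vol} bounds the integral by a multiple of $\varepsilon L^3$. On $\{d\geq R\}$, \eqref{far} gives $\varepsilon^{2\theta}L^{6-6\theta}\leq\varepsilon L^3$. Summing over dyadic $L\geq1$ yields
\[
\Bigl\|\sum_{i\neq j}w_iw_j\Bigr\|_{L^2}^2\lesssim\varepsilon^{1+2\theta}\sum_LL^{5-6\theta}\lesssim t^{3+6\theta}.
\]
Since $\theta>\frac56$, the sum converges and the bound is $o(t^8)$.
\end{proof}

\subsection{The Topology of the Resolution}

The quotient $X/\langle\tau\rangle$ is a well-known rational homology ball, and the skeleton below covers its pinwheel \cite{LeM}. What matters here is that the further quotient by $\sigma$ has no topology at all.

\begin{prop}\label{top}
The manifold $M_t$ is diffeomorphic to $\R^8$.
\end{prop}

\begin{proof}
\textbf{The orbifold is contractible.} The skeleton
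\[
\mathsf K=\{|x_1|=|x_2|,\ x_3^p\in[0,1]\}\subset X
\]
consists of $p$ discs with a common boundary circle. It is the preimage of a tree joining the centres, so its inclusion is a homotopy equivalence. Each reflection fixes an interval in $\mathsf K$ and a plane in $X$, and no other nontrivial subgroup has fixed points. By the equivariant Whitehead theorem,
\[
\mathcal O\simeq X/D_p\simeq\mathsf K/D_p.
\]
The last space is a half-disc attached along its boundary arc to an interval. The half-disc retracts onto this arc, so $\mathcal O$ is contractible.

\textbf{The resolution is contractible.} The core
\[
C_t=\bigl\{|y|^4\leq\Lambda^8(t^8+|y_2^2-y_1y_3|^2)\bigr\}\subset\C^3
\]
is star-shaped, and $\mathcal S\cong\R^4$. Collapsing the contractible subpolyhedra $\Pi_0\times C_t\subset M_t$ and $\mathcal S\subset\mathcal O$ does not change homotopy types. The proper map $\beta$ induces a homeomorphism of the two quotients. So $M_t$ is contractible.

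\textbf{The end is simply connected.} Let $X'\subset X$ be a large invariant ball. As $X'$ is simply connected, so is $\partial(B^4\times X')$. The group $D_p$ is generated by elements with fixed points on this boundary, so the quotient is simply connected \cite{Ar}. Thus $\mathcal O$ has arbitrarily small simply connected neighbourhoods of infinity.

Each fibre of $\beta$ is a point, a disc bundle over $S^2$, or a cone over $\R\mathrm P^3$. These are simply connected compact polyhedra. By Smale's mapping theorem \cite{Sm}, $\beta$ induces an isomorphism of fundamental groups over every connected open set. So $M_t$ is simply connected at infinity.

A contractible open manifold of dimension at least five that is simply connected at infinity is diffeomorphic to Euclidean space \cite{St}.
\end{proof}

\subsection{Proof of Theorem \ref{B}}

Fix a small $t$. Propositions \ref{perturb}, \ref{error} and \ref{top} give a closed Cayley form $\widetilde\Phi$ on $M_t\cong\R^8$, whose metric is complete and has bounded curvature.

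The weights $w_j$ tend to zero at infinity away from any conical neighbourhood of the singular set, and so does $\widetilde\Phi-\Phi_t$. Hence $(M_t,\widetilde\Phi)$ is weakly asymptotic to $\R^8/D_{p^2}$. The weights $(p,-2p,1,p-1)$ are nonzero modulo $p^2$, and so are their pairwise sums $\pm p$, $\pm(p+1)$, $\pm(2p-1)$. By Lemma \ref{hol} the holonomy group is $\Spin$.

Let $\mathcal C$ be a tangent cone at infinity. The map $\beta$ is Lipschitz, it is locally uniformly bi-Lipschitz outside the tube, and the tube has sublinear width. So $\beta$ induces a bi-Lipschitz homeomorphism $\mathcal C\to\R^8/D_{p^2}$, which is a local isometry over the regular part. The remainder of $\mathcal C$ is closed and has codimension four. In a noncollapsed Ricci limit space, removing such a set does not change distances \cite[Thm.~3.7]{CC}. The homeomorphism is therefore an isometry. The asymptotic volume ratio follows from volume convergence.\qed

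\subsection{Dimensional Reduction}

The same transverse model gives infinitely many flat $G_2$-cones with a contractible resolution.

\begin{prop}
Let $\Gamma\subset G_2$ be generated by $\frac1{p^2}(-p,1,p-1)$ and $(z,s)\mapsto(\bar z,-s)$, acting on $\C^3\oplus\R$. Then $\R^7/\Gamma$ is the tangent cone at infinity of a complete metric with holonomy $G_2$ on $\R^7$.
\end{prop}

\begin{proof}
Let $\tau$ act on $\C^2$ by $\mathrm{diag}(\eta^{-1},1)$ instead. The real part $x_0$ of the second coordinate is then $D_p$-invariant, and we make it periodic with period $t$. The planes $\Pi_j$ meet only in the $x_0$-axis. So the integral of $w_j^2$ over $\Pi_0$, modulo the period, is $\lesssim t\varepsilon^{2\theta}R^{1-6\theta}$, and Proposition \ref{error} remains true. We obtain an $S^1$-invariant closed Cayley form on $S^1\times M$. The proof of Proposition \ref{top}, with $B^3$ in place of $B^4$, shows that $M\cong\R^7$.

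Let $\xi$ be the one-form dual to the Killing field $\partial_{x_0}$. It equals $\mathrm dx_0$ for $\Phi_Z$ and for each copy of $\Phi_t^W$. The argument for \eqref{bilinear} thus shows that $\xi-\mathrm dx_0\in H^1$. Ricci-flatness gives $\mathrm d^*\mathrm d\xi=0$, and pairing this with $\xi-\mathrm dx_0$ gives $\mathrm d\xi=0$. So $\partial_{x_0}$ is parallel, and $M$ inherits a torsion-free $G_2$-structure.

The tangent cone is identified as before. If the holonomy group were smaller than $G_2$, there would be a parallel one-form. As in Lemma \ref{hol}, it would give a nonzero vector of $\R^7$ fixed by $\Gamma$, and there is none.
\end{proof}

\end{document}
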